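\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Gm{{\mathbb G}_{\mathrm m}}
\def\m{{\mathfrak m}}
\def\n{{\mathfrak n}}
\def\p{{\mathfrak p}}
\def\cO{{\mathcal O}}
\def\cI{{\mathcal I}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ext}{Ext}
\renewcommand{\labelenumi}{(\roman{enumi})}

\swapnumbers
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{bem}[defi]{Remark}
\newtheorem{satz}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}

\title{Weak Factorization for Threefolds in Arbitrary Characteristic}
\author{Claude}
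\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every proper birational map between regular excellent schemes of dimension three is a composition of blow-ups and blow-downs with regular centers. In particular, weak factorization holds for smooth projective threefolds over any perfect field and for arithmetic threefolds. The main point is that all steps of a suitable logarithmic minimal model program are locally toric.
\end{abstract}

\maketitle

\section{Introduction}

Two smooth projective surfaces with the same function field can be joined by a chain of blow-ups and blow-downs of points, whatever the characteristic. The corresponding statement in higher dimension, with smooth centers in place of points, is called \emph{weak factorization}. In characteristic zero it is a theorem of W{\l}odarczyk \cite{Wl03} and of Abramovich, Karu, Matsuki and W{\l}odarczyk \cite{AKMW}, and it is the standard way to show that a construction does not depend on the choice of a model. In positive and mixed characteristic it has remained open even in dimension three, where resolution of singularities is available (see \cite[2.3]{BK} for an example of the detours this causes).

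Br\"unjes and Serp\'e used enlargements of schemes to carry the theorem over to birational morphisms of bounded degree, provided the characteristic exceeds a bound depending on that degree \cite[9.10]{BS}. Abramovich and Temkin showed that weak factorization in dimension $d$ would follow in any characteristic from functorial resolution in dimension $d+1$ \cite[1.3.3]{AT}. The extra dimension comes from the birational cobordism, a scheme with $\Gm$-action which has to be resolved without losing control of its two ends. The mere existence of equivariant resolutions (see \cite{MN}) does not give this control, and the resolution theorem announced in \cite{PS} requires large characteristic. Cutkosky's independent proof for threefolds \cite{Cu} is confined to characteristic zero.

In this article we prove that \emph{weak factorization holds for all regular excellent schemes of dimension three} (Theorem \ref{thmMain}). There is no condition on the characteristic or on the residue fields, and there need not be a base field. As in characteristic zero, the centers avoid any given open set on which the map is an isomorphism, projectivity is preserved, and so is a boundary with simple normal crossings. For threefolds, the bound on the characteristic in \cite{BS} therefore disappears, and the length of a factorization can be bounded uniformly in all characteristics.

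We do not resolve any fourfold. Instead we find cobordisms which are regular to begin with. Let $Y\to X$ be a projective birational morphism of regular threefolds with simple normal crossing boundaries, which is an isomorphism outside these boundaries. We run the minimal model program of $Y$ over $X$ with the whole reduced boundary; this is possible by \cite{Ko21}. Each step has a local cobordism $\Spec A$, where $A$ is a graded ring of dimension at most four, and we show that $A$ is always \emph{regular}. So every step is locally toric, and toric factorization, which is a combinatorial statement, finishes the proof.

The regularity of $A$ cannot be seen on a single step. Adjunction only shows that $A$ is at worst related to a two-parameter family of rational double points, and such families do occur for other contractions of log smooth threefolds. We prove, however, that a double point always leaves a singularity on the boundary of the \emph{next} model. The program ends with a toroidal modification of $X$, which has no such singularity, and so we can argue by descending induction.

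Several ideas are borrowed. The description of a flip by a graded ring goes back to Reid \cite{Re} and Thaddeus \cite{Th}, and cobordisms are due to Morelli \cite{Mo} and W{\l}odarczyk. That each step has both a positive and a negative boundary component was exploited by de Fernex, Koll\'ar and Xu to collapse dual complexes \cite{dFKX} and by Hacon and Witaszek to construct flips in small characteristic \cite{HW}. Our use of big Cohen--Macaulay algebras to prove that a divisor is normal follows an idea of \cite{MSTWW}, and the resolution in \ref{satzRes} is a simple relative of those in \cite{Wl03} and \cite{Be}.

Section 2 fixes the language of factorizations, toroidal schemes and graded local rings. Section 3 contains the local algebra: it treats divisorially log terminal pairs whose boundary components are Cartier.

In section 4 we attach the ring $A$ to a step of the minimal model program and show that it is such a pair. Section 5 proves that $A$ is regular and deduces that the step is locally toric.

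Section 6 turns locally toric steps into blow-ups and blow-downs. In section 7 we put everything together and give applications.

\section{Basic definitions}

All schemes are noetherian, separated and excellent. A \emph{threefold} is an integral scheme of dimension three. A birational map is \emph{proper} if the closure of its graph is proper over both sides. We abbreviate ``simple normal crossings'' by \emph{snc}.

\begin{defi}\label{defWF}
Let $\Phi:X_1\dashrightarrow X_2$ be a proper birational map of regular threefolds which identifies a non-empty open subscheme $U$ of $X_1$ with an open subscheme of $X_2$. A \emph{weak factorization of $\Phi$ with respect to $U$} is a decomposition
\[
  X_1=V_0\dashrightarrow V_1\dashrightarrow\cdots\dashrightarrow V_l=X_2
\]
of $\Phi$ in which all $V_i$ are regular and each map or its inverse is the blow-up of a regular integral closed subscheme disjoint from $U$. It is called \emph{snc} if all $V_i\setminus U$ are snc divisors and the centers have normal crossings with them.
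\end{defi}

From resolution theory we need the following.

\begin{thm}\label{thmCJS}\textbf{(Cossart, Jannsen, Saito; Cossart, Piltant)}
Let $X$ be a regular threefold.
\begin{enumerate}
\item For a closed subset $C\neq X$, there is a sequence of blow-ups with regular centers over $C$ after which the preimage of $C$ is an snc divisor.
\item For a coherent ideal $\cI\neq0$, there is a sequence of blow-ups with regular centers over $V(\cI)$ after which $\cI$ becomes invertible.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite[0.3, 0.4]{CJS} for (i), and \cite[4.4]{CP} and \cite{CPS} for (ii).
\end{proof}

\begin{defi}\label{defTor}
Let $\Delta$ be a reduced divisor on a normal scheme $V$. A \emph{monomial} at $z\in V$ is a rational function whose divisor near $z$ is supported on $\Delta$. We call $(V,\Delta)$ \emph{toroidal} if the Zariski log structure formed by the regular monomials is log regular in the sense of \cite{Ka}. A \emph{toroidal modification} is the normalized blow-up of a fractional ideal which is locally generated by monomials.
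\end{defi}

\begin{bem}\label{bemTor}
We use the following standard facts (see \cite{Ka} and \cite{Ni}).
\begin{enumerate}
\item Let $O$ be a local ring, and let $Q$ be a finitely generated, saturated monoid without non-trivial units and of rank $\dim O$. A homomorphism $Q\to(O,\cdot)$ under which $Q\setminus\{0\}$ generates the maximal ideal defines a toroidal structure on $\Spec O$.
\item A toroidal scheme has a cone complex. Toroidal modifications are again toroidal and correspond to the projective subdivisions of this complex. They are stable under composition.
\item A toroidal scheme is regular if and only if its cones are. In that case $\Delta$ is snc, and blowing up the closure of a stratum corresponds to the star subdivision at the barycenter of its cone.
\item If $E$ is a Weil divisor supported on $\Delta$, then $\cO_V(E)$ is locally generated by monomials.
\end{enumerate}
\end{bem}

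Now let $\Lambda$ be a regular excellent local ring. All noetherian rings in the remainder of this section and in the next are essentially of finite type over $\Lambda$. If a normal domain $R$ is a quotient of codimension $c$ of a localized polynomial ring $P$ over $\Lambda$, its \emph{canonical module} is $\omega_R=\Ext^c_P(R,\det\Omega_{P/\Lambda})$. This reflexive module of rank one does not depend on $P$. It is graded if $R$ is (with $\Lambda$ in degree zero), and residue maps along homogeneous divisors preserve degrees.

\begin{defi}\label{defGraded}
Let $L$ be a free abelian group of finite rank. A noetherian $L$-graded ring $R$ is \emph{graded local} if its homogeneous non-units generate a proper ideal $\m$. Then $R/\m$ is a Laurent polynomial ring over a field, so $\m$ is prime. By the \emph{dimension} of $R$ we mean the height of $\m$.

Given a homomorphism $\lambda:L\to\Q$, the \emph{weight} of a homogeneous element $y$ of a graded module is $\lambda(y):=\lambda(\deg y)$.
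\end{defi}

Localization at $\m$ is exact and faithful on graded modules. So Nakayama's lemma and Krull's intersection theorem have graded versions. Moreover $R$ is regular or normal if $R_\m$ is, and the normalization of a reduced graded ring is graded (compare \cite{GW}).

\begin{lemma}\label{lemmaPres}
Let $R$ be a graded local ring which is a homogeneous localization of a graded $\Lambda$-algebra of finite type, and assume that its homogeneous units have weight zero. Let $y_1,\ldots,y_e$ be homogeneous generators of $\m$.
\begin{enumerate}
\item The weight of a non-zero homogeneous element of $R$ is the weight of a monomial in the $y_i$.
\item $R$ is a quotient of a regular graded local ring $P$ of the same kind, with a homogeneous regular system of parameters lifting $y_1,\ldots,y_e$, such that $\omega_P$ has a generator of weight $\sum\lambda(y_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
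A non-zero homogeneous element has a non-zero initial form in some $\m^k/\m^{k+1}$, which proves (i).

For (ii), write $R$ as a quotient of a graded local homogeneous localization $P'$ of a graded polynomial ring whose variables include the $y_i$. The variables of non-zero weight are non-units. Together with the $y_i$ and suitable elements of weight zero, they form a regular system of parameters of $P'$. So the weight of the generator of $\omega_{P'}$ is the sum of the weights of these parameters, and this sum is the same for every homogeneous basis of $\m_{P'}/\m_{P'}^2$. Since the $y_i$ generate $\m$, we can complete them to such a basis by homogeneous elements of the kernel of $P'\to R$. Let $P$ be the quotient by these elements, and apply adjunction.
\end{proof}

\section{Pairs with Cartier boundary}

\begin{defi}\label{defDlt}
Let $V$ be a normal integral scheme with non-zero functions $s_1,\ldots,s_r$. We say that $V$ is \emph{snc at a point} if the local ring there is regular and those $s_i$ which vanish at the point form part of a regular system of parameters.

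Let $R$ be a normal domain with $\omega_R$ invertible. We call $(R;s_1,\ldots,s_r)$ a \emph{Cartier dlt pair} if every divisor over $\Spec R$ whose center is not an snc point has log discrepancy at least $1$ with respect to $\Delta:=\dv(s_1\cdots s_r)$.
\end{defi}

Here a divisor over $\Spec R$ is a prime divisor $G$ on a normal birational $R$-scheme of finite type, and its center is the image of its generic point. If $\Omega$ generates $\omega_R(\Delta)$ at the center, the log discrepancy of $G$ is the integer $1+\ord_G\Omega$. The notion is stable under localization. Units among the $s_i$ play no role.

\begin{lemma}\label{lemmaTwo}
Let $(R;s_1,\ldots,s_r)$ be a Cartier dlt pair, where $R$ is local and the $s_i$ are non-units.
\begin{enumerate}
\item If $\dim R\leq1$, or if $\dim R=2$ and $r\geq1$, the pair is snc.
\item If $\dim R=2$, the embedding dimension of $R$ is at most three.
\end{enumerate}
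\end{lemma}

\begin{proof}
Assume that the closed point is not snc. In dimension one, it is itself a divisor with negative log discrepancy. Let $\dim R=2$ and $r\geq1$. If $R$ is singular, an exceptional curve $G$ of the minimal resolution has discrepancy at most $0$ for the empty boundary, so its log discrepancy for $\Delta$ is at most $1-\ord_Gs_1\leq0$. If $R$ is regular, the blow-up of the closed point gives log discrepancy $2-\ord(s_1\cdots s_r)\leq0$. This proves (i).

In (ii) we can assume that $R$ is singular. It is then a canonical Gorenstein surface singularity, that is, a rational double point, and has embedding dimension three (\cite[2.28, 2.29]{Ko13}, \cite[\S\S23--24]{Li}).
\end{proof}

The next lemma is the easy direction of adjunction (compare \cite[4.8]{Ko13}).

\begin{lemma}\label{lemmaAdj}
Let $(R;s_1,\ldots,s_r)$ be a Cartier dlt pair. Then $R/s_1R$ is reduced and regular in codimension one. If $N$ is the normalization of one of its irreducible components, then $(N;s_2,\ldots,s_r)$ is a Cartier dlt pair, and the residue of a generator of $\omega_R(\Delta)$ generates $\omega_N(\dv(s_2\cdots s_r))$.
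\end{lemma}

\begin{proof}
By \ref{lemmaTwo}(i), $R$ is snc at all primes of height at most two which contain $s_1$. Since $R/s_1R$ has no embedded primes and $\omega_N$ is reflexive, this gives everything except the bound on discrepancies.

Let $\p$ be the prime of our component, and let $G$ be a divisor on a normal birational $N$-algebra $N'$ of finite type whose center is not snc. The image of this center in $\Spec R$ is not snc either. Lift generators of $N'$ over $R/\p$ to $R_\p$, and let $R'\subseteq R_\p$ be the $R$-algebra they generate. Then $\Spec N'$ is a divisor in $\Spec R'$, and the local ring of $R'$ at the generic point of $G$ has dimension two.

Take a log resolution of this surface, including the boundary and the exceptional divisors over $R$. The strict transform $S$ of $\Spec N'$ has a point $\xi$ with $\cO_{S,\xi}=\cO_{\Spec N',G}$. Near $\xi$, the crepant pull-back of $\Delta$ is $S+bC$ with $C$ transversal to $S$ and $b\in\Z$. Taking residues, we see that $G$ has log discrepancy $1-b$. The blow-up of $\xi$ yields a divisor over $\Spec R$ with the same log discrepancy $2-1-b$, and its center is not snc. Hence $1-b\geq1$.
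\end{proof}

In positive characteristic, the ring $R/s_1R$ need not be normal. The following lemma takes the place of the missing vanishing theorems.

\begin{lemma}\label{lemmaNormal}
Let $(R,\m)$ be a normal local domain of dimension $d\geq3$, and let $0\neq s\in\m$. Assume that $\bar R:=R/sR$ is normal at all non-maximal primes, and let $N$ be its normalization.
\begin{enumerate}
\item $N$ is local, $M:=H^2_\m(R)$ has finite length, and there is an exact sequence
\begin{equation}\label{eqM}
  0\longrightarrow N/\bar R\longrightarrow M\xrightarrow{\ s\ }M\longrightarrow H^2_\m(N).
\end{equation}
\item If $N$ is regular, then $\bar R=N$.
\item If $d=3$ and the maximal ideal $\n$ of $N$ has generators $u,v,z$ with $uv=z^n$ for some $n\geq2$, then $\bar R=N$.
\end{enumerate}
\end{lemma}

\begin{proof}
The completion $\hat R$ is a domain of dimension at least three, so the punctured spectrum of $\hat R/s\hat R$ is connected \cite[XIII.2.1]{SGA2}. As $N/\bar R$ has finite length, it follows that $N$ is local. Since $R$ is catenary and satisfies $(S_2)$, the finiteness theorem \cite[VIII.2.3]{SGA2} shows that $M$ has finite length. Both $R$ and $N$ have depth at least two. Thus $H^1_\m(R)=0$, $H^1_\m(\bar R)=N/\bar R$ and $H^2_\m(\bar R)=H^2_\m(N)$, and we get \eqref{eqM}.

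By Nakayama's lemma, $\bar R=N$ as soon as the last map of \eqref{eqM} vanishes. This is clear if $N$ is regular and $d\geq4$. So let $d=3$.

By \cite[0.7.1]{An} (in dimension three see also \cite{Ho}), there is an $R$-algebra $B\neq\m B$ on which every system of parameters of $R$ is a regular sequence. Put $\bar B:=B/sB$. Then $H^2_\m(B)=0$ and $H^0_\m(\bar B)=H^1_\m(\bar B)=0$. So $\bar B$ equals its ring of sections over the punctured spectrum of $\bar R$ and is therefore an $N$-algebra, with $\n\bar B\neq\bar B$. The composition $M\to H^2_\m(N)\to H^2_\m(\bar B)$ factors through $H^2_\m(B)=0$. It thus suffices to show that $H^2_\m(N)\to H^2_\m(\bar B)$ is injective.

Let $x,y$ be a system of parameters of $N$. Since the lower local cohomology vanishes, the Koszul complex identifies $N/(x,y)$ and $\bar B/(x,y)$ with the annihilators of $(x,y)$ in $H^2_\m(N)$ and $H^2_\m(\bar B)$. Every non-zero submodule of $H^2_\m(N)$ meets this annihilator, so we only need $N/(x,y)\to\bar B/(x,y)$ to be injective. If $N$ is regular, we take $(x,y)=\n$ and are done.

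Otherwise we are in case (iii) and take $(x,y)=(u-v,z)$. Then $N/(x,y)$ has length two, with socle generated by $u$. Suppose that $u=e(u-v)+bz$ with $e,b\in\bar B$, and let $B'$ be the localization of $\bar B$ at a prime containing $\n\bar B$. Since $(1-e)u+ev=bz$, and one of $e$ and $1-e$ is a unit in $B'$, we can assume by symmetry that $v\in(u,z)B'$. As $z^n\in uB'$, the ideals $\n B'$ and $uB'$ have the same radical, so $H^2_\n(B')=0$. But this module contains $B'/(x,y)\neq0$, a contradiction.
\end{proof}

\begin{satz}\label{satzMany}
Let $(R;s_1,\ldots,s_r)$ be a Cartier dlt pair, where $R$ is local and the $s_i$ are non-units. If $\dim R\leq r+1$, the pair is snc.
\end{satz}

\begin{proof}
We use induction on $\dim R$, and by \ref{lemmaTwo} we can assume $\dim R\geq3$. By \ref{lemmaAdj} and induction, the normalization $N$ of $R/s_1R$ is snc with respect to $s_2,\ldots,s_r$. It remains to show $R/s_1R=N$. If this fails, let $\p$ be a minimal prime of the support of the quotient. Its height in $R$ is at least three by \ref{lemmaAdj}, and \ref{lemmaNormal}(ii), applied to $R_\p$, gives a contradiction.
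\end{proof}

\section{The graded ring of a step}

Until the end of section 6, we fix a regular threefold $X$ with function field $\cK$ and an snc divisor $D_X$, and we put $U:=X\setminus D_X$.

\begin{defi}\label{defModel}
A \emph{model} is a normal integral scheme $Z$ with a projective morphism to $X$ which is an isomorphism over $U$. Its \emph{boundary} is the reduced divisor $D_Z:=Z\setminus U$.
\end{defi}

We also fix a regular model $\pi:Y\to X$ with $D_Y$ snc. Let $S_1,\ldots,S_m$ be the components of $D_Y$, and let $L$ be the free abelian group on them. Because snc pairs are log canonical,
\[
  \Theta:=K_Y+D_Y-\pi^*(K_X+D_X)\in L
\]
is effective. It is also exceptional over $X$.

We call a model $Z$ a \emph{contraction of $Y$} if $Z\dashrightarrow Y$ contracts no divisor. For $E\in L\otimes\R$ we then write $E_Z$ for the push-forward of $E$ to $Z$. Note that $K_Z+D_Z$ and $\Theta_Z$ differ by the pull-back of a Cartier divisor on $X$.

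As $X$ is regular, there is a $\pi$-ample $\R$-divisor $H$ such that $-H$ is effective and its support is the exceptional locus of $\pi$. After a small perturbation, its non-zero coefficients are linearly independent over $\Q$.

\begin{thm}\label{thmMMP}\textbf{(Koll\'ar)}
The minimal model program for $(Y,D_Y)$ over $X$ with scaling of $H$ runs and terminates. That is, there are contractions $Y=Z_0,Z_1,\ldots,Z_q$ and $T_0,\ldots,T_{q-1}$ of $Y$, positive real numbers $r_j$ and $X$-morphisms
\[
  Z_j\xrightarrow{\ \varphi_j\ }T_j\xleftarrow{\ \varphi_j^+\ }Z_{j+1}
\]
with the following properties:
\begin{enumerate}
\item $E_{Z_j}$ is $\Q$-Cartier for all $E\in L$ and all $j$.
\item $(\Theta+r_jH)_{T_j}$ is $\R$-Cartier, with pull-back $(\Theta+r_jH)_{Z_j}$.
\item $\varphi_j$ is not an isomorphism, and $-\Theta_{Z_j}$ is $\varphi_j$-ample.
\item $\varphi_j^+$ contracts no divisor, and $\Theta_{Z_{j+1}}$ is $\varphi_j^+$-ample.
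\item $\Theta_{Z_q}$ is nef over $X$.
\end{enumerate}
\end{thm}

\begin{proof}
This is \cite[Theorems 2 and 9]{Ko21}, applied to the log resolution $\pi$ of the excellent three-dimensional pair $(X,D_X)$. There is no condition on the characteristic, because only flips with a relatively ample boundary component occur (see \cite{HW}, \cite{TY} and \cite{BMP}). All the schemes in question are ample models of divisors $\Theta+rH$, so the assertion is local on $X$.
\end{proof}

For the rest of this section, let $Z\xrightarrow{\varphi}T\xleftarrow{\varphi^+}Z^+$ be one of these \emph{steps}, and let $r$ be its number $r_j$.

\begin{lemma}\label{lemmaLambda}
There is a homomorphism $\lambda:L\to\Q$ with $\lambda(\Theta)=-1$ such that for $E\in L$:
\begin{enumerate}
\item If $\lambda(E)=0$, then $E_T$ is $\Q$-Cartier with pull-backs $E_Z$ and $E_{Z^+}$.
\item If $\lambda(E)>0$, then $E_Z$ is $\varphi$-ample. If $\lambda(E)<0$, then $E_{Z^+}$ is $\varphi^+$-ample.
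\item If $\lambda(E)\leq0$, then $\varphi_*\cO_Z(E_Z)=\varphi^+_*\cO_{Z^+}(E_{Z^+})$.
\end{enumerate}
Among the $S_i$ there are components $S$ and $S'$ with $\lambda(S)<0<\lambda(S')$.
\end{lemma}

\begin{proof}
Those $E\in L\otimes\R$ for which $E_T$ is $\R$-Cartier with pull-back $E_Z$ form a rational subspace $W$. It contains $\Theta+rH$ and the pull-backs of the components of $D_X$, but not $\Theta$. A rational linear form which vanishes on $W$ and on $\Theta$ vanishes on $H$. By the choice of $H$, it then vanishes on every exceptional $S_i$, so it is zero. Hence $W$ is a hyperplane. Let $\lambda$ be its equation with $\lambda(\Theta)=-1$. Since $E+\lambda(E)\Theta\in W$, we get (i) and (ii).

The component $S$ exists because $\Theta$ is effective. The component $S'$ exists because $\pi^*D_X$ lies in $W$ and has only positive coefficients.

Part (iii) is clear if $\varphi$ contracts no divisor. Otherwise it contracts exactly $S$, since $S_Z$ contains every contracted curve. Then all $E_T$ are $\Q$-Cartier, so $Z^+=T$, and $E_Z=\varphi^*E_T+cS_Z$ with $c=\lambda(E)/\lambda(S)\geq0$. This implies (iii).
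\end{proof}

We call $t\in T$ \emph{critical} if $\varphi^{-1}(t)$ has positive dimension. Near any other point $\varphi$ is an isomorphism, and so is $\varphi^+$, because $\Theta_T$ is $\Q$-Cartier there. An index $t$ denotes base change to $\Spec\cO_{T,t}$.

\begin{defi}\label{defA}
Write the group ring of $L$ over $\cK$ as $\cK[L]=\cK[s_1^{\pm1},\ldots,s_m^{\pm1}]$, with $s_i$ of degree $S_i$, and let $\mathbf s^E$ be the monomial of degree $E$. For $V\in\{Z_0,\ldots,Z_q\}$ and for $t\in T$ we put
\[
  \hat V:=\Spec_V\bigoplus_{E\in L}\cO_V(E_V)\,\mathbf s^E,
  \qquad
  A:=\bigoplus_{E\in L}H^0\bigl(Z_t,\cO(E_Z)\bigr)\,\mathbf s^E.
\]
The $s_i$ are functions on $\hat V$ and on $\Spec A$, and ``snc'' refers to these functions. We write $s$ and $s'$ for those belonging to $S$ and $S'$. As base ring $\Lambda$ we take the local ring of $X$ at the image of $t$.
\end{defi}

Over the open set where all $E_V$ are Cartier, $\hat V\to V$ is a torsor under $\Gm^m$, and $\dv s_i$ is the pull-back of $(S_i)_V$. In particular, $\hat V$ is snc over every point at which $V\dashrightarrow Y$ is a local isomorphism.

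\begin{satz}\label{satzA}
The ring $A$ is a normal graded local domain of finite type over $A_0=\cO_{T,t}$. Let $\m$ be its maximal homogeneous ideal and $L'$ the group of degrees of its homogeneous units.
\begin{enumerate}
\item $\dim A=\dim\cO_{T,t}+\rk L/L'$. If $t$ is critical, then $L'$ has finite index in $\ker\lambda$, so that $\dim A\leq4$ and $s,s'\in\m$.
\item $\hat Z_t$ is the open subscheme of $\Spec A$ on which some homogeneous element of positive weight is invertible.
\item $\Spec A[1/s]$ is an open subscheme of $\hat Z^+_t$.
\item If $t$ is not critical, then $\Spec A=\hat Z^+_t$, and $L/L'$ is finite.
\end{enumerate}
\end{satz}

\begin{proof}
The ring $A$ is the intersection of $\cK[L]$ with valuation rings, one for each prime divisor of $Z_t$, so it is normal. By \ref{lemmaLambda}(i), $L'$ contains a subgroup of finite index of $\ker\lambda$. Choose $E^+$ with $\lambda(E^+)>0$ which is Cartier on $Z$ and $Z^+$. Up to multiplication by units, every homogeneous element lies in one of finitely many modules $\bigoplus_{k\in\Z}A_{E+kE^+}$. By \ref{lemmaLambda}, the parts with $k\gg0$ and $k\ll0$ are finite over the section rings of the ample divisors $E^+$ on $Z_t$ and $-E^+$ on $Z_t^+$. So $A$ is of finite type. It is graded local because $A_0$ is local.

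The quotient $A/\m$ is the group ring of $L'$ over the residue field of $t$, so the formula in (i) is the dimension formula for $A_0\subseteq A$. If $E\in L'$, then $E_Z$ is principal on $Z_t$. For critical $t$ this forces $\lambda(E)=0$.

Let $a=h\,\mathbf s^E\in A$ be non-zero with $\lambda(E)>0$. The complement of the ample divisor $\dv h+E_Z$ in $Z_t$ is affine, and $A[1/a]$ is the ring of functions on its preimage in $\hat Z_t$. These complements cover $Z_t$, which proves (ii). By \ref{lemmaLambda}(iii), the same argument applies to $s$ and $Z_t^+$ and proves (iii). Part (iv) is clear.
\end{proof}

For a valuation $v$ of $\cK$ with a center on a model $V$ and a $\Q$-Cartier divisor $E$ on $V$, we define $v(E)$ by means of a local equation of a multiple of $E$.

\begin{lemma}\label{lemmaMono}
Let $v$ be a real valuation of $\cK$ with a center on $X$. Then $v(\Theta)\geq v(\Theta_{Z_j})$ for all $j$. If equality holds, $Z_j\dashrightarrow Y$ is a local isomorphism at the center of $v$.
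\end{lemma}

\begin{proof}
It suffices to show $v(\Theta_Z)>v(\Theta_{Z^+})$ whenever the center $t$ of $v$ on $T$ is critical. For sufficiently divisible $k$, the divisors $-k\Theta_Z$ and $k\Theta_{Z^+}$ are generated by their sections over $\cO_{T,t}$. So there are elements $h\,\mathbf s^{-k\Theta}$ and $h^+\mathbf s^{k\Theta}$ of $A$ with $v(h)=kv(\Theta_Z)$ and $v(h^+)=-kv(\Theta_{Z^+})$. They have non-zero weight and thus lie in $\m$. Hence $hh^+$ is a non-unit of $\cO_{T,t}$, and $v(hh^+)>0$.
\end{proof}

\begin{satz}\label{satzDlt}
$(A;s_1,\ldots,s_m)$ is a Cartier dlt pair, and $\omega_A(\dv(s_1\cdots s_m))$ is free with a homogeneous generator of weight $1$.
\end{satz}

\begin{proof}
Let $\eta$ generate $\omega_X(D_X)$ over $\Lambda$, and put
\[
  \Omega:=\eta\otimes\frac{ds_1}{s_1}\wedge\cdots\wedge\frac{ds_m}{s_m},
  \qquad
  \Omega_A:=\mathbf s^{-\Theta}\,\Omega.
\]
The weight of $\Omega_A$ is $\lambda(-\Theta)=1$. We check in codimension one that it is a generator. This is clear on $\Spec A[1/s_1\cdots s_m]=U_t\times\Gm^m$.

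Suppose $s_i$ is not a unit. Then $S_i$ is a divisor on $Z_t$. An element $h\,\mathbf s^E$ of $A$ is divisible by $s_i$ if and only if $S_i$ occurs in $\dv h+E_Z$, so $s_iA$ is prime. By \ref{satzA}(ii), this prime is a point of $\hat Z_t$ above the generic point of $S_i$, where $\hat Z\to Z$ is a torsor. If $a_i$ is the coefficient of $S_i$ in $\Theta$, then $\eta$ and hence $\Omega$ have order $a_i-1$ there. So $\Omega_A$ has a simple pole, as required.

Now let $G$ be a divisor over $\Spec A$, let $w:=\ord_G$, and let $v$ be the restriction of $w$ to $\cK$. The valuation $w$ has a center on $Y\times(\P^1)^m$. On this scheme, $D_Y$ and the toric boundary form an snc divisor, and $\Omega$ is a section of the log canonical sheaf whose divisor is the pull-back of $\Theta$. Since snc pairs are log canonical, $1+\ord_G\Omega\geq v(\Theta)$. Therefore
\begin{equation}\label{eqDiscr}
  1+\ord_G\Omega_A\ \geq\ \bigl[v(\Theta)-v(\Theta_Z)\bigr]+\bigl[v(\Theta_Z)-w(\mathbf s^\Theta)\bigr].
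\end{equation}
The first bracket is non-negative by \ref{lemmaMono}. As in the proof of that lemma, choose $a=h\,\mathbf s^{-k\Theta}\in A$ with $v(h)=kv(\Theta_Z)$. The second bracket equals $w(a)/k$, so it is non-negative too.

If the log discrepancy of $G$ is less than $1$, both brackets vanish. Then $a$ is invertible at the center of $G$, so this center lies in $\hat Z_t$. Its image in $Z$ is the center of $v$, where $Z$ is isomorphic to $Y$ by \ref{lemmaMono}. Hence the center of $G$ is an snc point.
\end{proof}

\section{The regularity theorem}

We begin at the end of the program.

\begin{lemma}\label{lemmaEnd}
$Z_q$ is a toroidal modification of $(X,D_X)$, and $\hat Z_q$ is snc.
\end{lemma}

\begin{proof}
Put $V:=Z_q$. The divisor $\Theta_V$ is effective, exceptional and nef over $X$, so it vanishes by the negativity lemma. Thus all components of $D_V$ have log discrepancy zero for $(X,D_X)$. Such a divisor is reached by successive blow-ups of its centers, and all these centers are strata (\cite[2.11, 2.22]{Ko13}). So its valuation is monomial.

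Since $X$ is regular, there is a relatively ample divisor $E$ supported on $D_V$. The direct image of $\cO_V(kE)$ on $X$ is defined by inequalities for monomial valuations, so it is locally generated by monomials. For sufficiently divisible $k$, its blow-up is $V$. This proves the first claim.

Let $z\in V$, and let $J$ be the set of those $i$ with $z\in(S_i)_V$. These divisors are $\Q$-Cartier, so the cone of $z$ is simplicial of dimension $|J|$. The maximal ideal of $\cO_{V,z}$ is thus generated by monomials and $\dim\cO_{V,z}-|J|$ further elements. Consider the graded local ring $\bigoplus_E\cO_V(E_V)_z\,\mathbf s^E$, which has dimension $\dim\cO_{V,z}$. By \ref{bemTor}(iv), it is spanned over $\cO_{V,z}$ by elements $h\,\mathbf s^E$ with $h$ a monomial, and each of these is a unit times a product of powers of the $s_i$ with $i\in J$. So its maximal homogeneous ideal is generated by these $s_i$ and $\dim\cO_{V,z}-|J|$ further elements.
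\end{proof}

The following proposition is the heart of the matter.

\begin{satz}\label{satzStep}
Let $Z\to T\leftarrow Z^+$ be a step, and assume that $\hat Z^+$ is snc. Then $\Spec A$ is snc for every $t\in T$.
\end{satz}

\begin{proof}
It suffices to show that $A$ is snc at $\m$. By \ref{satzA}(iv) we can assume that $t$ is critical, so that $s,s'\in\m$. If $\dim A\leq3$, or if a third $s_i$ lies in $\m$, we are done by \ref{satzDlt} and \ref{satzMany}. So we assume that $\dim A=4$ and that all $s_i$ other than $s$ and $s'$ are units.

\medskip
\textbf{First} we pass to a surface. The ring $A$ is snc at every prime $\p\subsetneq\m$ containing $s'$: this follows from \ref{satzMany} if $s\in\p$, and from \ref{satzA}(iii) and our hypothesis otherwise. Let $N$ be the normalization of $A/s'A$, and let $F$ be the normalization of $N/sN$. We can apply \ref{lemmaNormal}(i) to $(A_\m,s')$ and then to $(N_\m,s)$. So $N$ and $F$ are graded local domains of dimension three and two. They are finite over $A$, so their homogeneous units have weight zero. By hypothesis,
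\begin{equation}\label{eqReg}
  N[1/s]=(A/s'A)[1/s]\quad\text{is regular.}
\end{equation}

If $F$ is regular, then \ref{lemmaNormal}(ii) gives $N/sN=F$. Then $N$ is regular, and the same lemma gives $A/s'A=N$. So $A/(s,s')=F$ is regular of dimension two, and $A$ is snc. From now on we assume that $F$ is singular, and we will contradict \eqref{eqReg}.

Applying \ref{lemmaAdj} twice, we see that $F$ is a Cartier dlt pair without boundary and that $\omega_F$ has a generator of weight $1$. By \ref{lemmaTwo}(ii), its maximal homogeneous ideal $\m_F$ is minimally generated by three homogeneous elements $x_1,x_2,x_3$. By \ref{lemmaPres} we have $F=\bar P/(\bar f)$, where $\bar P$ is regular with parameters $x_1,x_2,x_3$ and $\bar f\in(x_1,x_2,x_3)^2$ is homogeneous. Adjunction gives
\begin{equation}\label{eqWeight}
  \lambda(x_1)+\lambda(x_2)+\lambda(x_3)-\lambda(\bar f)=1.
\end{equation}

A curve in $\varphi^{-1}(t)$ lies in $S_Z$ and meets $S'_Z$. So $s$ and $s'$ have a common zero on $\hat Z_t$, and by \ref{satzA}(ii) the ring $F$ has non-zero elements of positive weight. This leaves two cases:
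\begin{itemize}
\item[(a)] No non-zero homogeneous element of $F$ has negative weight.
\item[(b)] Both signs occur among the weights of $F$.
\end{itemize}

\medskip
\textbf{Second} we show $N/sN=F$ in case (a). We have
\[
  H^3_{(x_1,x_2,x_3)}(\bar P)=\varinjlim_k\ (x_1x_2x_3)^{-k}\cdot\bar P/(x_1^k,x_2^k,x_3^k),
\]
and since all $\lambda(x_i)\geq0$, the weights of this module are at most $-\sum\lambda(x_i)$. The connecting homomorphism embeds $H^2_\m(F)$ into it and lowers weights by $\lambda(\bar f)$. By \eqref{eqWeight}, all weights of $H^2_\m(F)$ are at most $-1$.

Put $M:=H^2_\m(N)$ and consider the graded version of \eqref{eqM},
\[
  0\longrightarrow F/(N/sN)\longrightarrow M\xrightarrow{\ s\ }M\longrightarrow H^2_\m(F).
\]
The first map raises weights by $-\lambda(s)>0$, and the last map preserves them. Suppose $M\neq0$. It has finite length as a graded module, so only finitely many weights occur in it. Multiplication by $s$ lowers weights. Therefore an element of maximal weight does not lie in $sM$, and so its weight is at most $-1$. An element of minimal weight is killed by $s$, and so its weight is at least $-\lambda(s)>0$. This is absurd. Hence $M=0$ and $N/sN=F$.

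\medskip
\textbf{Third} we determine $F$ and show $N/sN=F$ in case (b). The degrees of the units of $F$ have finite index in $\ker\lambda$, and both signs occur. So every non-zero homogeneous element divides a non-zero element of the normal local domain $F_0$. After tensoring with the fraction field of $F_0$, the ring $F$ thus becomes a Laurent polynomial ring in $m$ variables. The dimension formula reads $2=\dim F_0+m-(m-1)$. Hence $F_0$ is a discrete valuation ring, and each non-zero $F_E$ is free of rank one over it.

Let $Q$ be the monoid of non-zero homogeneous elements of $F$ modulo units. It is generated by its irreducible elements. Its group has rank two, one for the valuation of $F_0$ and one for the weight. It is saturated because $F$ is normal.

A homogeneous element of $\m_F^2$ is a sum of products of two homogeneous non-units, all lying in the same $F_E\cong F_0$. It is a multiple of one of these products, so it is reducible. Moreover, two irreducible elements whose degrees differ by the degree of a unit are associated, since one divides the other. So the irreducible elements of $Q$ form a basis of $\m_F/\m_F^2$, and there are exactly three of them.

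The three minimal generators of such a monoid, the lattice points of a plane cone, satisfy a relation $uv=z^n$ with $n\geq2$. After absorbing a unit into $u$, we can thus take $(x_1,x_2,x_3)=(u,v,z)$ with $uv=z^n$ in $F$. By \ref{lemmaNormal}(iii) we get $N/sN=F$.

The element $uv-z^n$ of $\bar P$ has order two and is a multiple of $\bar f$, so we can take $\bar f=uv-z^n$. Now \eqref{eqWeight} says $\lambda(z)=1$. By \ref{lemmaPres}(i), one of the generators has negative weight, say $\lambda(u)<0$.

\medskip
\textbf{Finally} we find a singular point of $N[1/s]$. In both cases, the maximal homogeneous ideal of $N$ is generated by $s$ and homogeneous lifts of $x_1,x_2,x_3$. By \ref{lemmaPres} we have $N=P/(f)$, where $P$ is regular with parameters $x_1,x_2,x_3,s$ and $f$ is homogeneous. We can take $\bar P=P/sP$ and $\bar f=f\bmod s$. It suffices to find a prime $\p$ of $P$ with $s\notin\p$ and $f\in\p^2$.

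In case (a), put $\p:=(x_1,x_2,x_3)$. We have $\lambda(x_i)\leq\lambda(f)$ for all $i$. Indeed, if $\lambda(x_1)>\lambda(f)$, say, then $\bar f\in(x_2,x_3)^2$, because $\bar P$ has no negative weights. But then $F$ would be singular in codimension one. Now write $f=f_2+sg$ with homogeneous $f_2\in\p^2$ and $g$, so that $\lambda(g)>\lambda(f)$. By \ref{lemmaPres}(i), the weights of $P/\p$ are at most zero. Those of $P/\p^2$ are therefore at most $\max\lambda(x_i)\leq\lambda(f)$. Hence $g\in\p^2$ and $f\in\p^2$.

In case (b), after multiplying by a unit we have $f=uv-z^n+sg$ with $\lambda(g)>n$. The weights of $P/(v,z)$ are at most zero, since $u$ and $s$ have negative weight. So those of $P/(v,z^2)$ are at most $1$, and $g=av+bz^2$ with homogeneous $a$ and $b$. We get
\[
  f=(u+sa)\,v+(sb-z^{n-2})\,z^2,
\]
and $\p:=(u+sa,v,z)$ has the required properties.
\end{proof}

\begin{thm}\label{thmReg}
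All the schemes $\hat Z_0,\ldots,\hat Z_q$ are snc. For every step and every $t\in T$, the ring $A$ is regular and has a homogeneous regular system of parameters which contains the non-units among the $s_i$.
\end{thm}

\begin{proof}
We use descending induction, starting with \ref{lemmaEnd}. If $\hat Z^+$ is snc, then so are all the rings $A$ of that step by \ref{satzStep}, and then so is $\hat Z$ by \ref{satzA}(ii).
\end{proof}

\begin{defi}\label{defChart}
A \emph{chart} of a model $T$ at a point $t$ is a toroidal structure on $\Spec\cO_{T,t}$ whose divisor contains $D_T$. Two models $V_1$ and $V_2$ with $X$-morphisms to $T$ are \emph{toroidally related over $T$} if every $t\in T$ has a chart for which both $(V_1)_t$ and $(V_2)_t$ are toroidal modifications.
\end{defi}

Charts at different points are not required to be compatible.

\begin{cor}\label{corToric}
For every step, $Z$ and $Z^+$ are toroidally related over $T$.
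\end{cor}

\begin{proof}
Let $t\in T$, let $\m_t$ be the maximal ideal of $A_0=\cO_{T,t}$, and let $x_1,\ldots,x_d$ be parameters of $A$ as in \ref{thmReg}. Choose units $\varepsilon_E$ of degree $E$ for $E\in L'$, multiplicatively in $E$.

Every $A_E$ is spanned over $A_0$ by elements of the form $\varepsilon_{E'}x^\alpha$. This is clear modulo any power of $\m$. The space $A_E/\m_tA_E$ has finite dimension, so Krull's theorem for $A/\m_tA$ gives $\m^k\cap A_E\subseteq\m_tA_E$ for large $k$, and Nakayama's lemma applies.

The map $\Z^d\to L/L'$, $\alpha\mapsto\deg x^\alpha$, is surjective, because each $s_i$ is a unit or a parameter. By \ref{satzA}(i), its kernel $M$ has rank $\dim A_0$. It contains an element with only positive entries, since either $L/L'$ is finite or the parameters include $s$ and $s'$, whose weights have opposite signs. So the saturated monoid $Q:=M\cap\N^d$ generates $M$. Map $M$ to $\cK^\times$ by $\alpha\mapsto x^\alpha/\varepsilon_{\deg x^\alpha}$. Then $Q\setminus\{0\}$ generates $\m_t=\sum_ix_iA_{-\deg x_i}$, and we get a toroidal structure by \ref{bemTor}(i).

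A local equation of $D_X$ is a unit of $A$ times $\mathbf s^{\pi^*D_X}$. So it is a monomial, and our structure is a chart. Quotients of two of the above generators of $A_E$ come from $M$, so $A_E$ is isomorphic to a monomial fractional ideal. By \ref{lemmaLambda}, $Z_t$ and $Z_t^+$ are the blow-ups of $A_E$ for sufficiently divisible $E$ with $\lambda(E)>0$ and $\lambda(E)<0$ respectively.
\end{proof}

\section{Relating steps and blow-ups}

Each $Z_j$ takes part in two steps, with unrelated charts. So we need a resolution which is toroidal for all charts at once.

\begin{satz}\label{satzRes}
Let $Z$ be a model which has a chart at every point and whose boundary components are $\Q$-Cartier. Then there is a regular model $\tilde Z\to Z$ with snc boundary and with the following property. If $V$ is $Z$ or a localization $Z_t$ over a model $T$, and if $V$ carries a toroidal structure whose divisor contains $D_Z$, then $\tilde Z\times_ZV\to V$ is a toroidal modification. If $Z$ is regular, then $\tilde Z=Z$.
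\end{satz}

\begin{proof}
Let $L_Z$ be the group of Weil divisors supported on $D_Z$, and let $C_z$ be the divisor class group of $\cO_{Z,z}$. The local rings of $X$ are factorial and $Z\setminus D_Z=U$, so $L_Z\to C_z$ is surjective. Denote its kernel by $L_z$. A fixed multiple of $L_Z$ lies in all $L_z$, so only finitely many subgroups $L_z$ occur, and $\mu:=\max_z|C_z|$ is finite.

Take any chart at $z$, with boundary components $\Delta_1,\ldots,\Delta_k$. Then $C_z$ is the quotient of $\bigoplus\Z\Delta_j$ by the divisors of monomials. So the cone of the chart is simplicial of multiplicity $|C_z|$. If $\mu=1$, then $Z$ is regular with snc boundary, and we put $\tilde Z:=Z$.

Otherwise choose one of the subgroups $L_z$ of index $\mu$ and a non-zero homomorphism $\gamma:L_Z\to\Q/\Z$ which vanishes on it. Write $\{\gamma(E)\}\in[0,1)$ for the representative of $\gamma(E)$, put $n:=(\mu!)^2$, and define the coherent ideal
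\[
  \cJ:=\sum\cO_Z(E_1)\cdots\cO_Z(E_l)\subseteq\cO_Z,
\]
where the sum is over all finite families in $L_Z$ with $\sum E_i=0$ and $\sum\{\gamma(E_i)\}\geq n$. By \ref{bemTor}(iv), $\cJ$ is generated by monomials in every chart. Let $Z'\to Z$ be its normalized blow-up.

Let $z$ be any point. If there is an $E\in L_z$ with $\gamma(E)\neq0$, then $n$ copies each of $E$ and $-E$ show that $\cJ_z=\cO_{Z,z}$. This applies to all points of $U$, so $Z'$ is a model.

Otherwise $\gamma$ factors through $C_z$. In a chart at $z$, the numbers $\nu_j:=\{\gamma(\Delta_j)\}$ are then the coordinates of a non-zero lattice point $\nu$ of the cone, with respect to the primitive generators of its rays. We claim that $\cJ_z$ is generated by the regular monomials $h$ with $\nu(h)\geq n$.

For a monomial $h_i\in\cO_Z(E_i)_z$, write $\dv h_i+E_i=\sum_jb_{ij}\Delta_j$. Then $\sum_jb_{ij}\nu_j$ is non-negative and represents $\gamma(E_i)$, so it is at least $\{\gamma(E_i)\}$. Summing over $i$ gives one inclusion. Conversely, let $\dv h=\sum b_j\Delta_j\geq0$ with $\sum b_j\nu_j\geq n$. Write $\Delta_j=E_j+\dv g_j$ with $E_j\in L_Z$, and put $E_0:=-\sum b_jE_j$. Then $g_j\in\cO_Z(E_j)_z$ and $h/\prod g_j^{b_j}\in\cO_Z(E_0)_z$, so $h\in\cJ_z$.

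By the choice of $n$, the divisor $(n/\nu_j)\Delta_j$ is principal whenever $\nu_j\neq0$. The order function of $\cJ_z$ on the cone is therefore $y\mapsto n\min_{\nu_j\neq0}y_j/\nu_j$, and over $z$ the morphism $Z'\to Z$ is the star subdivision at $\nu$. The new cones are simplicial of multiplicity at most $\max_j\nu_j\cdot|C_z|<\mu$.

Thus $Z'$ again satisfies our hypotheses, and either $\mu$ or the number of subgroups $L_z$ of index $\mu$ has dropped. After finitely many repetitions we arrive at $\tilde Z$. The stated property holds because each ideal we blew up is generated by monomials in every chart.
\end{proof}

Next we recall toric weak factorization (\cite{Da}, \cite{Mo}, \cite{Wl97}, \cite{AMR}). It is a statement about fans, so the precise form we need can be read off from characteristic zero.

\begin{lemma}\label{lemmaFan}
Let $\Sigma$ be a regular subdivision of a strictly convex rational cone $\sigma$, and let $\Sigma'$ be a regular projective subdivision of $\Sigma$ which agrees with $\Sigma$ on $\partial\sigma$. Then $\Sigma'$ and $\Sigma$ are joined by a chain of regular projective subdivisions of $\Sigma$, in which neighbors differ by the star subdivision at the barycenter of a cone not contained in $\partial\sigma$.
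\end{lemma}

\begin{proof}
The associated morphism of smooth toric varieties over $\C$ has a relatively ample exceptional divisor. So it is the blow-up of a torus invariant ideal $\cI$ which is trivial on the open set $W$ given by the cones in $\partial\sigma$. By \cite[1.2, 1.3.3(1)]{AT}, this blow-up factors into blow-ups and blow-downs with smooth centers disjoint from $W$, every intermediate variety is the blow-up of an ideal on the target which is trivial on $W$, and all these data are compatible with automorphisms preserving $\cI$. They are therefore torus invariant. The centers are then disjoint unions of orbit closures, which we blow up one at a time.
\end{proof}

\begin{satz}\label{satzGlue}
Let $V_1$ and $V_2$ be regular models which are toroidally related over a model $T$. Then $V_1\dashrightarrow V_2$ has an snc weak factorization with respect to $U$ whose members are models.
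\end{satz}

\begin{proof}
Let $\Xi\subseteq D_T$ be the closed set over which $V_1\dashrightarrow V_2$ is not an isomorphism. It has codimension at least two, so it contains only finitely many points $t$ with $\dim\cO_{T,t}=2$. We first remove these.

Let $t$ be such a point, and suppose that $V_1\dashrightarrow V_2$ is not defined at a point $y$ above $t$. The closure $C$ of $y$ is an irreducible component of the locus of indeterminacy. Over the chart at any point of $T$, this locus is a union of strata, namely of those whose cone is not contained in a cone of the other subdivision. So over each chart, $C$ is empty or the closure of a stratum. Hence $C$ is regular and has normal crossings with the boundary, and its blow-up is still toroidally related to $V_2$. The same applies with $V_1$ and $V_2$ interchanged.

Now $(V_1)_t$ and $(V_2)_t$ are regular surfaces. Finitely many such blow-ups on the first make the map a morphism over $t$. By the factorization theorem for surfaces, finitely many on the second then make it an isomorphism over $t$ (\cite[4.1, 26.1]{Li}). Nothing has changed outside the closure of $t$. So we can assume that $\Xi$ is a finite set of closed points.

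Let $t\in\Xi$, let $\sigma$ be the cone of the chart at $t$, and let $\Sigma_1\neq\Sigma_2$ be the subdivisions belonging to $V_1$ and $V_2$. They agree on the cone of every point of $\Spec\cO_{T,t}$ other than $t$. So $\{t\}$ is a stratum, and $\Sigma_1$ and $\Sigma_2$ agree on $\partial\sigma$. Take their coarsest common refinement and resolve it by star subdivisions of non-regular cones. The result $\Sigma_3$ is a regular projective subdivision of both, unchanged on $\partial\sigma$. The fans $\Sigma_3$ for all $t\in\Xi$ define a regular model $V_3$ which dominates $V_1$ and $V_2$ and agrees with them outside $\Xi$.

Apply \ref{lemmaFan} to $\Sigma_3$ and $\Sigma_i$. Each fan of the chain is given by a monomial ideal on $(V_i)_t$ which is trivial outside the fiber over $t$. This fiber is closed in $V_i$, so the ideal extends by the unit ideal and defines a regular model, projective over $V_i$. Neighboring models differ by the blow-up of the closure of a stratum in the fiber over $t$. Such a center has normal crossings with the toroidal divisor, and thus with the boundary. Treating the points of $\Xi$ one after another, we obtain factorizations of $V_3\to V_1$ and $V_3\to V_2$.
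\end{proof}

\section{Weak factorization and uniform bounds}

\begin{satz}\label{satzMorph}
Let $X$ and $Y$ be regular threefolds, and let $\pi:Y\to X$ be a projective morphism which is an isomorphism over a non-empty open subscheme $U$. Assume that $X\setminus U$ and $Y\setminus U$ are snc divisors. Then $\pi$ has an snc weak factorization with respect to $U$ whose members are projective over $X$.
\end{satz}

\begin{proof}
Let $Y=Z_0,\ldots,Z_q$ be as in \ref{thmMMP}. By \ref{corToric} and \ref{lemmaEnd}, every $Z_j$ has charts at all points, so we have the resolutions $\tilde Z_j$ of \ref{satzRes}, with $\tilde Z_0=Y$. By \ref{corToric} and \ref{satzRes}, $\tilde Z_j$ and $\tilde Z_{j+1}$ are toroidally related over $T_j$. By \ref{lemmaEnd} and \ref{satzRes}, $\tilde Z_q$ and $X$ are toroidally related over $X$. Now apply \ref{satzGlue} to each of these pairs.
\end{proof}

\begin{thm}\label{thmMain}
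Let $\Phi:X_1\dashrightarrow X_2$ be a proper birational map between regular, integral, separated, excellent noetherian schemes of dimension three, and let $U$ be a non-empty open subscheme on which $\Phi$ is an isomorphism. Then $\Phi$ has a weak factorization
\[
  X_1=V_0\dashrightarrow V_1\dashrightarrow\cdots\dashrightarrow V_l=X_2
\]
with respect to $U$ with the following properties:
\begin{enumerate}
\item There is an index $i_0$ such that $V_i\to X_1$ is a projective morphism for $i\leq i_0$ and $V_i\to X_2$ is a projective morphism for $i\geq i_0$.
\item If $X_1\setminus U$ and $X_2\setminus U$ are snc divisors, the factorization is snc.
\end{enumerate}
\end{thm}

\begin{proof}
By \ref{thmCJS}(i) we can assume that both complements of $U$ are snc divisors. We now argue as in \cite[1.3.1]{AKMW}. By \cite[I.5.7.12]{RG}, a proper morphism which is an isomorphism over $U$ is dominated by a blow-up with center disjoint from $U$. Apply this and \ref{thmCJS}(ii) to the projection from the graph of $\Phi$ to $X_1$. We get a regular $X_1'$, projective over $X_1$, with a proper morphism to $X_2$. Applying the same to $X_1'\to X_2$, followed by \ref{thmCJS}(i), we get a regular $Y$ which is projective over $X_2$ and dominates $X_1'$, such that $Y\setminus U$ is an snc divisor. All these morphisms are isomorphisms over $U$.

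Since $Y$ is projective over $X_2$, it is projective over $X_1'$ and hence over $X_1$. The theorem follows from \ref{satzMorph}, applied to $Y\to X_1$ and $Y\to X_2$.
\end{proof}

\begin{cor}\label{corField}
Let $k$ be a perfect field. Every birational map between smooth proper threefolds over $k$ is a composition of blow-ups and blow-downs of smooth proper threefolds along closed points and smooth curves. The centers can be chosen disjoint from any open set on which the map is an isomorphism. If the two threefolds are projective, all intermediate ones can be chosen projective.
\end{cor}

\begin{proof}
Over a perfect field, regular schemes of finite type are smooth. So this is a special case of \ref{thmMain}.
\end{proof}

\begin{cor}\label{corDVR}
Let $R$ be an excellent discrete valuation ring, and let $W$ be a smooth, proper, integral surface over its fraction field. Any two regular proper flat $R$-models of $W$ whose reduced special fibers are snc are joined by a chain of such models, in which neighbors differ by the blow-up of a regular center that lies in the special fiber and has normal crossings with it.
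\end{cor}

\begin{proof}
Apply \ref{thmMain} with $U:=W$.
\end{proof}

We return to the setting of \cite[9.9]{BS}. There a \emph{WF-datum of complexity $c$} consists of a birational morphism $\Phi:X\to Y$ of nonsingular closed subvarieties of $\P^c_k$ and an open set $U\subseteq X$ on which $\Phi$ is an isomorphism. One requires that $X$, $Y$ and the graph of $\Phi$ have degree at most $c$, and that $X\setminus U$ has at most $c$ components, each of degree at most $c$.

\begin{cor}\label{corBound}
For every $c$ there is a number $l(c)$ such that every three-dimensional WF-datum of complexity $c$, over an algebraically closed field of any characteristic, has a weak factorization of length at most $l(c)$.
\end{cor}

\begin{proof}
We use the transfer argument of Br\"unjes and Serp\'e. Suppose that for each $i$ there is such a datum without a factorization of length at most $i$. In an enlargement, an infinite index gives a datum of finite complexity over a *algebraically closed *field $k$ which has no *factorization of finite length. By the proof of \cite[9.8]{BS}, it is induced by an ordinary WF-datum over $k$; the characteristic is not used in that part of the proof. This datum has dimension three by \cite[6.4]{BS}, so it has a weak factorization by \ref{corField}. By \cite[9.7]{BS} we get a *factorization of the same finite length, a contradiction.
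\end{proof}

\begin{bem}
Our argument is limited to dimension three, both by \ref{thmMMP} and by the bound $\dim A\leq4$. It does not give \emph{strong} factorization, where all blow-ups precede all blow-downs. For projective threefolds in characteristic zero, that statement was recently obtained in \cite{Oda} with the help of Cutkosky's toroidalization theorem.
\end{bem}

\end{document}
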